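\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}

\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\G{\mathcal{G}}
\def\smin{\sigma_{\min}}
\def\mach{\epsilon_{\rm mach}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Stable Gaussian Elimination without Pivoting\\ via Random Circulant Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a bounded number of randomized fast Fourier transforms can replace pivoting in Gaussian elimination. Specifically, we multiply an arbitrary invertible $n\times n$ matrix by an alternating product of random circulant and random diagonal unitary matrices, at a cost of $O(n^2\log n)$ operations. We show that, with high probability, elimination without pivoting then has normwise growth at most $n^{2+o(1)}$, whatever the condition number of the input. Fast randomization of this kind was proposed in 1995, but polynomial bounds for arbitrary inputs were known only for dense multipliers. For the total growth that we bound, the exponent $2$ is optimal even among dense unitary multipliers. The analysis combines a chaining estimate for random circulant matrices with a bound on the distance from a random point to the zeros of a multi-affine polynomial.
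\end{abstract}

\section{Introduction}

Gaussian elimination solves a linear system $Ax=b$, with $A\in\C^{n\times n}$, by factoring $A$ into triangular matrices. Its accuracy in finite precision is governed by the growth of the intermediate matrices, that is, of the Schur complements \cite{Higham}. The usual safeguard against growth is pivoting. Pivoting requires a data-dependent search and exchange at every step, which is costly on parallel machines. Moreover, the standard rules do not ensure polynomial growth. The worst case is exponential for partial pivoting, and quasi-polynomial for rook and complete pivoting \cite{SU26}.

In 1995, Parker \cite{Parker} and Parker and Pierce \cite{PP} proposed to use randomization instead. In its one-sided form, their method draws a random matrix $U$ with the structure of a fast transform, independently of $A$, and solves
\begin{equation}\label{eq:system}
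UAx=Ub
\end{equation}
with no pivoting at all. Methods of this type work well in practice \cite{BDHT}.

The theory has lagged behind. For fast multipliers, the original results say that no pivot is exactly zero, which does not exclude exponential growth. In fact, a single random circulant multiplier fails on certain inputs \cite{PZ}. Polynomial bounds for arbitrary inputs are available for Haar distributed multipliers \cite{DGR,Urschel}, but applying one of these is as expensive as the elimination itself. To our knowledge, the following question has remained open.
\begin{quote}
Is there a well-conditioned random matrix $U$, applicable to a vector in $O(n\log n)$ operations, such that for every invertible $A$, elimination without pivoting on $UA$ has polynomial growth with high probability?
\end{quote}

\subsection{Contributions}
We answer this question in the affirmative. Our multiplier is the randomized Fourier transform, iterated a fixed number of times. Theorem \ref{main} and its complements show the following.
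\begin{itemize}
\item For every invertible $A$, with high probability, the norms of all Schur complements of $UA$ sum to at most $n^{2+o(1)}\|UA\|$.
\item No unitary multipliers drawn independently of $A$ achieve a smaller exponent for this sum (Proposition \ref{lower}).
\item The factorization computed in floating point arithmetic is backward stable, unless $A$ is numerically singular up to a polynomial factor (Corollary \ref{float}).
\end{itemize}
The multiplier is unitary in the complex case, and there is a real version with bounded condition number. The results are asymptotic. We use $10^5$ transforms and have not tried to minimize this number. We make no claim about Parker's recursive butterflies, or about diagonal matrices that contain only signs.

Our starting point is the method that Feng, Krahmer, and Saab \cite{FKS} used for Sigma-Delta quantization, building on \cite{KMR,RV08}. They control the error of a recursive algorithm through an estimate, uniform over sparse vectors, for a random circulant matrix composed with other factors. To prove it, they condition on the other factors, exchange the roles of the signal and the random vector, and chain in the supremum norm of the Fourier transform. We use this argument to show that a vector cannot be sparse at two non-adjacent stages of the transform (Lemma \ref{sparse}). A bootstrap then shows that every vector has non-negligible entries in two thirds of all intermediate positions (Proposition \ref{spread}).

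The main new step turns this uniform estimate into invertibility of \emph{square} blocks, where there is no oversampling to exploit. We exchange signal and randomness a second time, and view $Uu$ as a function of the random parameters. The uniform estimate implies that small changes of the parameters can move $Uu$ in any direction. Hence a nearly singular block is \emph{exactly} singular for nearby parameters. This is unlikely, because the determinant of the block is affine in each parameter.

\section{Background and notation}

\subsection{Notation and basic definitions}
Let $[n]=\{1,\dots,n\}$. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, $\smin$ for the smallest singular value, and $|B|$ for the entrywise modulus of $B$. The submatrix with rows $J$ and columns $I$ is $B_{J,I}$, and $B_{[k]}=B_{[k],[k]}$. We abbreviate $(B^{-1})^*$ to $B^{-*}$. The set of vectors in $\C^n$ with norm at most $1$ and at most $s$ nonzero entries is $\Sigma_s$. For $v\in\C^n$ we count the non-negligible entries by
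\[
\nu(v,\epsilon)=\#\{i:\ |v_i|>\epsilon/\sqrt n\}.
\]
The letters $c,C$ denote positive absolute constants, and $f\lesssim g$ means $f\le Cg$. Throughout, $n$ exceeds a sufficiently large absolute constant, and
\begin{equation}\label{eq:param}
T=10^5,\qquad N=nT,\qquad \lambda=e^{\sqrt{\log n}},\qquad s_0=\Big\lceil \frac{n}{\log^6 n}\Big\rceil,\qquad \epsilon_0=e^{-(\log n)^{1/20}}.
\end{equation}
Note that $\lambda=n^{o(1)}$, and that $\lambda$ and $1/\epsilon_0$ grow faster than any power of $\log n$.

\subsection{Random circulant multipliers}
We call an $n\times n$ matrix \emph{flat} if it is unitary and all its entries have modulus $n^{-1/2}$. Examples are the normalized Fourier and Walsh--Hadamard matrices and their adjoints.

\begin{definition}\label{def:U}
Fix flat matrices $F_1,\dots,F_T$. For $z=(z_{t,i})\in\C^N$ put $D_t=\diag(z_{t,1},\dots,z_{t,n})$ and
\[
U(z)=F_TD_T\cdots F_2D_2F_1D_1 .
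\]
The \emph{random multiplier} is $U=U(z)$, where the $z_{t,i}$ are independent copies of a random variable $\xi$ with one of the following two laws:
\begin{itemize}
\item[(C)] $\xi$ is uniform on the unit circle;
\item[(R)] $\xi=\pm e^{\gamma/T}$, with a uniform sign and an independent $\gamma$ uniform on $[-1,1]$.
\end{itemize}
\end{definition}

If the $F_t$ alternate between the Fourier matrix $F$ and $F^*$, then $U$ is an alternating product of the circulant matrices $F^*D_{2j}F$ and the diagonal matrices $D_{2j-1}$. It can be applied to a vector in $O(n\log n)$ operations, and under (C) it is unitary. Walsh--Hadamard matrices and the law (R) give a real multiplier at the same cost. In that case one first pads $A$ with a multiple of the identity, so that $n$ is a power of two.

We use three properties shared by both laws. First, $-\xi$, $\bar\xi$, and $1/\xi$ are all distributed as $\xi$. Second, $e^{-1/T}\le|\xi|\le e^{1/T}$. Third,
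\begin{equation}\label{eq:conc}
\P(|\xi-a|\le\rho)\le T\rho\qquad\text{for all } a\in\C,\ \rho>0.
\end{equation}
Indeed, a disc of radius $\rho$ meets the unit circle in an arc of length at most $2\pi\rho$, and the law (R) has density at most $T/2$ on the real line.

The partial products are denoted by
\[
V_1=I,\qquad V_{t+1}=F_tD_tV_t,\qquad\text{so that } V_{T+1}=U.
\]
By the second property, $\|V_{t'}V_t^{-1}\|\le e$ for all $t,t'$. Also, $V_t(z)^{-*}=V_t(1/\bar z)$, where operations on $z$ are entrywise. For any $z\in\C^N$ without zero entries we define the \emph{overlap}
\begin{equation}\label{eq:overlap}
\omega(z)=\min_{\|u\|=\|y\|=1}\ \sum_{t=1}^T\sum_{i=1}^n |(V_tu)_i|\,|(V_t^{-*}y)_i| .
\end{equation}

\subsection{Gaussian elimination}
Elimination without pivoting on an invertible matrix $B$ succeeds if and only if all the blocks $B_{[k]}$ are invertible. It then yields $B=LR$, with $L$ unit lower triangular and $R$ upper triangular. The matrix that remains after $k$ steps, padded with zeros, is the Schur complement
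\[
S_k(B)=B-B_{[n],[k]}\,B_{[k]}^{-1}\,B_{[k],[n]},\qquad S_0(B)=B,\qquad S_n(B)=0 .
\]
We measure stability by the \emph{total growth}
\[
\Gamma(B)=\frac{1}{\|B\|}\sum_{k=0}^{n-1}\|S_k(B)\|,
\]
and set $\Gamma(B)=\infty$ if the elimination breaks down.

This quantity controls the customary ones. Wilkinson's entrywise growth factor is at most $n\Gamma(B)$. Furthermore, if $l_k$ is the $k$-th column of $L$ and $r_k$ is the $k$-th row of $R$, then $l_kr_k=S_{k-1}(B)-S_k(B)$. Taking entrywise moduli does not change the norm of a rank-one matrix, so
\[
\big\||L||R|\big\|\le\sum_{k=1}^n\|l_kr_k\|\le2\,\Gamma(B)\,\|B\| .
\]

\subsection{Probabilistic tools}
We need two standard inequalities. The first is Hoeffding's inequality, applied to real and imaginary parts. For independent copies $\xi_i$ of $\xi$ and $a\in\C^n$, it gives
\begin{equation}\label{eq:hoeff}
\P\Big(\Big|\sum_i a_i\xi_i\Big|>\tau\|a\|\Big)\le4e^{-\tau^2/16}.
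\end{equation}
For the second, let $\mathcal N(\mathcal S,d,\epsilon)$ be the least number of balls of radius $\epsilon$ that cover a metric space $(\mathcal S,d)$, and let $\|\cdot\|_{\psi_2}$ be the subgaussian norm.

\begin{thm}[Dudley's inequality, see {\cite[Theorem 8.1.6]{Vershynin}}]\label{dudley}
Let $(X_a)_{a\in\mathcal S}$ be a complex random process with continuous paths on a compact metric space, such that $\|X_a-X_b\|_{\psi_2}\lesssim d(a,b)$. Then for $\tau>0$, with probability at least $1-4e^{-\tau^2}$,
\[
\sup_{a,b}|X_a-X_b|\lesssim\int_0^\infty\sqrt{\log\mathcal N(\mathcal S,d,\epsilon)}\,d\epsilon+\tau\operatorname{diam}(\mathcal S).
\]
\end{thm}

\section{Related work}

\subsection{Randomization in place of pivoting}
The reports \cite{Parker,PP} show that random butterflies and the randomized Fourier transform almost surely remove zero pivots. Pan, Qian, and Yan \cite{PQY} proved that dense Gaussian multipliers stabilize elimination for well-conditioned inputs, and tested circulant multipliers numerically. Pan and Zhao \cite{PZ} found inputs on which a random circulant multiplier fails, and proved positive results for structured multipliers when the \emph{input} is random. Peca-Medlin and Trogdon \cite{PT} determined the growth of certain random butterfly matrices themselves, which corresponds to the input $A=I$.

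For arbitrary inputs, Demmel, Grigori, and Rusciano \cite{DGR} showed that Haar multipliers make the expected logarithm of the growth $O(\log n)$. Urschel \cite{Urschel} recently obtained tight estimates for Haar preconditioning. These are the closest earlier results, and both use dense matrices. As is usual in this setting, we remove the conditioning of the input by a QR factorization. The following elementary lemma records this reduction.

\begin{lem}\label{reduction}
Let $B=WH$, where $H$ is invertible and upper triangular, $\|W\|\le5$, and all blocks $W_{[k]}$ are invertible. Put $h_0=1$ and $h_k=\|W_{[k]}^{-1}\|$. Then elimination on $B$ succeeds, and
\[
\|S_k(B)\|\le50h_k\|H\|\quad(0\le k\le n),\qquad \|l_k\|\le5h_k\quad(1\le k\le n).
\]
\end{lem}
\begin{proof}
We have $B_{[k]}=W_{[k]}H_{[k]}$ and $B_{[n],[k]}=W_{[n],[k]}H_{[k]}$. Hence $S_k(B)=S_k(W)H$. Since $h_k\ge1/5$, we get $\|S_k(W)\|\le5+25h_k\le50h_k$. Finally, $l_k$ is the last column of $B_{[n],[k]}B_{[k]}^{-1}=W_{[n],[k]}W_{[k]}^{-1}$.
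\end{proof}

\subsection{Invertibility of random matrices}
Sankar, Spielman, and Teng \cite{SST} bounded the growth after adding Gaussian noise to $A$. This changes the system, and the bound deteriorates as the noise decreases. Chenakkod, Derezi\'nski, Dong, and Rudelson \cite{CDDR} constructed additive perturbations that use only $O(n)$ random numbers and control the condition number of the whole matrix. Rudelson and Vershynin \cite{RV14} proved a polynomial lower bound on $\smin(M+U)$ for Haar unitary $U$. The case $k=n$ of Proposition \ref{invert} below is an analogue of their theorem for a fast transform.

Several of our ingredients have precedents. Estimating a condition number by the measure of a neighborhood of the singular instances is the approach of Demmel \cite{Demmel}, and structured distances to singularity were studied by Rump \cite{Rump}. Positivity of the overlap \eqref{eq:overlap} is a form of the complement property from phase retrieval \cite{BCMN}. The iteration in Lemma \ref{steer} is that of Graves \cite{Graves}. Treating nearly sparse vectors separately by a net is standard in random matrix theory \cite{RVLO}.

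\section{Main results}

Our goal is the following theorem. It holds for both laws in Definition \ref{def:U} and for any choice of the flat matrices.

\begin{thm}\label{main}
Let $A\in\C^{n\times n}$ be invertible, let $U$ be the random multiplier, and let $1/n\le\delta<1$. With probability at least $1-\delta$, elimination without pivoting on $UA$ succeeds and yields $UA=LR$ with
\[
\max\{\Gamma(UA),\ \|L\|\}\ \le\ K:=\frac{n^2e^{3\sqrt{\log n}}}{\delta}.
\]
\end{thm}

\begin{proof}
Write $A=QH$ with $Q$ unitary and $H$ upper triangular. Let $W=UQ$, $h_0=1$, and $h_k=1/\smin(W_{[k]})$. Proposition \ref{invert} below provides an event $\G$ of probability at least $1-n^{-2}$ such that
\[
\P(\G\cap\{h_k\ge x\})\lesssim\lambda^2n\,\frac{\log x}{x}\qquad\text{for all } x\ge n,\ k\in[n].
\]
Thus, outside an event of probability $O(\lambda^2n^{-2}\log n)\le\delta/2$, the event $\G$ holds and all $h_k$ are less than $n^4$. Integrating the tail bound gives $\E[\mathbf 1_\G\min(h_k,n^4)]\lesssim\lambda^2n\log^2n$. By Markov's inequality, with probability at least $1-\delta$,
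\begin{equation}\label{eq:sumh}
\sum_{k=0}^nh_k\lesssim\frac{\lambda^2n^2\log^2n}{\delta}=\frac{\log^2 n}{\lambda}\,K .
\end{equation}
Since $\|H\|=\|A\|\le e\|UA\|$ and $\log^2n=o(\lambda)$, Lemma \ref{reduction} completes the proof.
\end{proof}

\begin{prop}\label{invert}
The event $\G=\{\omega(z)\ge\lambda^{-2}\}$ has probability at least $1-n^{-2}$. Moreover, let $k\in[n]$, let $P\in\C^{k\times n}$ have orthonormal rows, let $Q\in\C^{n\times k}$ have orthonormal columns, and let $M\in\C^{k\times k}$ be arbitrary. Then for $0<\sigma\le1/n$,
\[
\P\big(\G\cap\{\smin(M+PUQ)\le\sigma\}\big)\lesssim\lambda^2n\,\sigma\log(1/\sigma).
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{spread} below to $z$ and to $1/\bar z$, which has the same law. With probability at least $1-4n^{-3}$, for all unit vectors $u,y$, there are at least $N/3$ terms in \eqref{eq:overlap} in which both factors exceed $1/(\lambda\sqrt n)$. Then $\omega(z)\ge T/(3\lambda^2)$, which proves the first claim.

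For the second claim, consider the polynomial
\begin{equation}\label{eq:p}
p(z)=\det(M+PU(z)Q),\qquad z\in\C^N .
\end{equation}
As a function of a single variable $z_{t,i}$, the matrix $U(z)$ is affine, with a slope of rank at most one. So $p$ is \emph{multi-affine}: it has degree at most one in each variable. By Lemma \ref{nonzero}, it is not the zero polynomial.

Suppose that $\G$ holds and that $\|(M+PUQ)v\|\le\sigma$ for some unit vector $v$. Set
\[
u=Qv,\qquad w=-U^{-1}P^*(M+PUQ)v,\qquad\text{so that }\|u\|=1,\quad \|w\|\le e\sigma .
\]
We apply Lemma \ref{steer} with $\omega=\lambda^{-2}$ and $\rho=2e\lambda^2\sigma$. This is allowed because $\sigma\le1/n$ and $\lambda=n^{o(1)}$. We obtain $z'\in\C^N$ with $\|z'-z\|_\infty\le e\rho$ and $U(z')u=U(u+w)$. As $PP^*=I$,
\[
(M+PU(z')Q)v=(M+PUQ)v+PUw=0 .
\]
Hence $p$ has a zero within $\ell_\infty$-distance $2e^2\lambda^2\sigma$ of $z$. By Lemma \ref{tube}, this has probability $O(\lambda^2n\sigma\log(1/\sigma))$.
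\end{proof}

We first prove the three lemmas just used, and then turn to Proposition \ref{spread}.

\begin{lem}\label{steer}
There is an absolute constant $c>0$ with the following property. Suppose that all entries of $z$ have modulus in $[e^{-1/T},e^{1/T}]$, that $\omega(z)\ge\omega$ for some $\omega\in(0,1]$, and that $0<\rho\le c\omega$. Then for every unit vector $u$ and every $w$ with $\|w\|\le\omega\rho/2$ there is $\zeta\in\C^N$ with $\|\zeta\|_\infty\le\rho$ and
\[
U\big(z(1+\zeta)\big)u=U(z)(u+w).
\]
\end{lem}

\begin{proof}
Write $\zeta=(\zeta_1,\dots,\zeta_T)$ with $\zeta_t\in\C^n$, and let $X_t=V_t^{-1}\diag(\zeta_t)V_t$, where $V_t=V_t(z)$. Since $F_tD_t=V_{t+1}V_t^{-1}$,
\begin{equation}\label{eq:product}
U\big(z(1+\zeta)\big)=U(z)\,(I+X_T)\cdots(I+X_1).
\end{equation}
We expand $(I+X_T)\cdots(I+X_1)u=u+\mathcal L\zeta+\mathcal R(\zeta)$, where $\mathcal R$ collects the terms of degree at least two. Exchanging the diagonal and the vector, the linear term is
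\[
\mathcal L\zeta=\sum_{t=1}^TV_t^{-1}\diag(V_tu)\,\zeta_t .
\]
For every unit vector $y$,
\[
\max_{\|\zeta\|_\infty\le1}\operatorname{Re}(y^*\mathcal L\zeta)=\sum_{t,i}|(V_t^{-*}y)_i|\,|(V_tu)_i|\ge\omega .
\]
By the separation theorem, the image under $\mathcal L$ of the unit ball of $\ell_\infty$ contains the Euclidean ball of radius $\omega$. So each $b\in\C^n$ has a preimage of $\ell_\infty$-norm at most $\|b\|/\omega$.

Next, $\|X_t\|\le e^2\|\zeta\|_\infty$. Hence, for $\|\zeta\|_\infty,\|\zeta'\|_\infty\le\rho\le1$,
\[
\|\mathcal R(\zeta)-\mathcal R(\zeta')\|\le\sum_{j=2}^T\binom Tj je^{2j}\rho^{j-1}\|\zeta-\zeta'\|_\infty\le C\rho\|\zeta-\zeta'\|_\infty\le\frac\omega2\|\zeta-\zeta'\|_\infty,
\]
provided that $c$ is small enough.

Start from $\zeta^{(0)}=0$. Given $\zeta^{(m)}$, let $w_m=w-\mathcal L\zeta^{(m)}-\mathcal R(\zeta^{(m)})$, and choose $\zeta^{(m+1)}$ with
\[
\mathcal L(\zeta^{(m+1)}-\zeta^{(m)})=w_m,\qquad\|\zeta^{(m+1)}-\zeta^{(m)}\|_\infty\le\|w_m\|/\omega .
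\]
Then $w_{m+1}=\mathcal R(\zeta^{(m)})-\mathcal R(\zeta^{(m+1)})$. By induction, $\|w_m\|\le2^{-m}\|w\|$ and $\|\zeta^{(m+1)}\|_\infty\le2\|w\|/\omega\le\rho$. The iterates therefore converge to a solution of $\mathcal L\zeta+\mathcal R(\zeta)=w$.
\end{proof}

\begin{lem}\label{nonzero}
The polynomial \eqref{eq:p} is not identically zero.
\end{lem}

\begin{proof}
Let $\Omega$ be the set of $z\in\C^N$ without zero entries for which $\omega(z)>0$. It is open, and it is nonempty by the first claim of Proposition \ref{invert}. Choose $z\in\Omega$ maximizing the rank of $B=M+PU(z)Q$.

Suppose that $B$ is singular, and take nonzero $v,w$ with $Bv=0$ and $w^*B=0$. The vectors $u=Qv$ and $y=U(z)^*P^*w$ are nonzero. Hence there is a pair $(t,i)$ with $(V_tu)_i\ne0$ and $(V_t^{-*}y)_i\neq0$. Let $e_i$ be the $i$-th standard basis vector. By \eqref{eq:product}, multiplying $z_{t,i}$ by $1+\zeta$ adds $\zeta fg^*$ to $B$, where
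\[
f=PU(z)V_t^{-1}e_i,\qquad g^*=e_i^*V_tQ .
\]
We have $w^*f\ne0$ and $g^*v\ne0$. So $f$ lies outside the column space of $B$, and $g^*$ lies outside its row space. The rank therefore increases for every $\zeta\ne0$. For small $\zeta$ the new point is still in $\Omega$, a contradiction.
\end{proof}

\begin{lem}\label{tube}
Let $p$ be a nonzero multi-affine polynomial on $\C^N$, and let $z_1,\dots,z_N$ be independent copies of $\xi$. For $\rho>0$ and $b=2T\rho$,
\[
\P\big(p(z')=0\text{ for some }z'\in\C^N\text{ with }\|z'-z\|_\infty\le\rho\big)\le2Nb\,\big(1+\log(1+1/b)\big).
\]
\end{lem}

\begin{proof}
For $I\subseteq[N]$ let $\partial_I=\prod_{i\in I}\partial/\partial z_i$. For $0\le j\le N$ define
\[
m_j=\sum_{I\subseteq[j]}\rho^{|I|}\,|\partial_Ip(z)| .
\]
The sequence $m_j$ is nondecreasing. Since $\xi$ has no atoms, $m_0=|p(z)|>0$ almost surely. By Taylor's formula, $|p(z')-p(z)|\le m_N-m_0$ whenever $\|z'-z\|_\infty\le\rho$. So the event in the lemma implies $m_N\ge2m_0$.

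We bound the ratios $m_j/m_{j-1}$ one at a time. Condition on all variables except $z_j$. The vector $(\rho^{|I|}\partial_Ip(z))_{I\subseteq[j-1]}$ equals $f+z_jg$ for fixed vectors $f,g$, and
\[
m_{j-1}=\|f+z_jg\|_1,\qquad m_j=m_{j-1}+\rho\|g\|_1 .
\]
Let $a\in\C$ minimize $\|f+ag\|_1$. Then $|z_j-a|\,\|g\|_1\le\|f+z_jg\|_1+\|f+ag\|_1\le2m_{j-1}$, so
\[
\frac{m_j}{m_{j-1}}\le1+\frac{2\rho}{|z_j-a|}.
\]
By \eqref{eq:conc}, $T|z_j-a|$ stochastically dominates a uniform variable on $[0,1]$. Consequently,
\[
\E\log\frac{m_j}{m_{j-1}}\le\int_0^1\log\Big(1+\frac bx\Big)dx=\log(1+b)+b\log(1+1/b)\le b\big(1+\log(1+1/b)\big).
\]
Sum over $j$ and apply Markov's inequality to the nonnegative variable $\log(m_N/m_0)$ at the level $\log2$.
\end{proof}

It remains to establish the uniform estimate behind the event $\G$. Its proof uses none of the preceding results of this section.

\begin{prop}\label{spread}
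With probability at least $1-2n^{-3}$, the following holds for every unit vector $x\in\C^n$: at most $N/3$ of the $N$ numbers $|(V_tx)_i|$, $t\in[T]$, $i\in[n]$, are less than or equal to $1/(\lambda\sqrt n)$.
\end{prop}

\begin{proof}
Define $s_j=2^js_0$ and $\epsilon_{j+1}=\epsilon_j^{21/20}$, starting from \eqref{eq:param}. Let $J$ be the first index with $s_J>n$. Then $2^{J-1}\le\log^6n$. Since $6\log_2(21/20)<0.43$,
\[
\log(1/\epsilon_J)=(21/20)^J(\log n)^{1/20}\le\tfrac{21}{20}(\log n)^{0.48}\le\sqrt{\log n}.
\]
Thus $\epsilon_j\ge1/\lambda$ for all $j\le J$.

Write $x^t=V_tx$ and $\tilde x^t=D_tx^t$. The norms of these vectors lie in $[1/e,e]$, and corresponding entries of $x^t$ and $\tilde x^t$ agree in modulus up to a factor of $2$. They satisfy
\begin{equation}\label{eq:chains}
x^{t+1}=F_tD_tx^t,\qquad\tilde x^{t-1}=F_{t-1}^*D_t^{-1}\tilde x^t .
\end{equation}
As $D_t^{-1}$ is distributed as $D_t$, both recursions have the form considered in Lemma \ref{net} below. We assume the conclusion of that lemma for both recursions, for every starting index in $[T]$, and for $(s,\epsilon)=(s_j,\epsilon_j)$ with $0\le j<J$. We also assume the conclusion of Lemma \ref{sparse}. The total failure probability is at most $2TJn^{-4}+n^{-3}\le2n^{-3}$.

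Suppose that a unit vector $x$ violates the assertion. Call $t\in[T]$ \emph{deficient} if $\nu(x^t,1/\lambda)\le3n/4$. The number $d$ of deficient indices satisfies $d+(T-d)/4\ge T/3$, so $d\ge T/9$. We show by induction on $j\le J$ that
\begin{equation}\label{eq:induct}
\nu(x^t,\epsilon_j)\ge s_j\quad\text{for all but at most two }t\in[T].
\end{equation}
For $j=J$ this is impossible, since $s_J>n$, and the proposition follows.

If \eqref{eq:induct} fails for $j=0$, then there are two exceptional indices with $t'\ge t+2$. Discarding their small entries, we approximate $x^t$ and $x^{t'}$ to within $\epsilon_0$ by vectors in $e\Sigma_{s_0}$. Lemma \ref{sparse} then gives
\[
e^{-2}\le\|x^{t'}\|^2=(x^{t'})^*V_{t'}V_t^{-1}x^t\le\frac{e^2}{100}+2e^2\epsilon_0,
\]
which is false for large $n$.

Now assume \eqref{eq:induct} for some $j<J$, and suppose that $\nu(x^{t_0},\epsilon_{j+1})<2s_j$ for some $t_0\in[T]$. On one side of $t_0$ there are at least $(d-1)/2$ deficient indices. For all but at most two of them, the neighboring index $t$ in the direction of $t_0$ satisfies $\nu(x^t,\epsilon_j)\ge s_j$. Note that $(d-1)/2-2\ge4800$.

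If this side is $t>t_0$, then $v=x^{t_0}$ violates the conclusion of Lemma \ref{net} for the first recursion in \eqref{eq:chains}. Otherwise, $v=\tilde x^{t_0}$ violates it for the second; the factors of $2$ in that lemma absorb the difference between $x^t$ and $\tilde x^t$. Hence no such $t_0$ exists, and \eqref{eq:induct} holds for $j+1$.
\end{proof}

The base of the induction is where we use the conditional chaining argument of \cite{FKS}. It is essential that it reaches the sparsity $n/\log^6n$. Only $O(\log\log n)$ doubling steps then remain, and this keeps $\lambda$ subpolynomial.

\begin{lem}\label{sparse}
With probability at least $1-n^{-3}$, for all $t,t'\in[T]$ with $t'\ge t+2$,
\[
\sup_{a,b\in\Sigma_{s_0}}|b^*V_{t'}V_t^{-1}a|\le\frac1{100}.
\]
\end{lem}

\begin{proof}
Fix $t,t'$ and write $s=s_0$. We have $V_{t'}V_t^{-1}=FDY$, where $F=F_{t'-1}$, $D=D_{t'-1}=\diag(\xi_i)$, and $Y$ is independent of $D$. In turn, $Y=F_{t'-2}D_{t'-2}Y'$, where $Y'$ is independent of $D_{t'-2}$ and $\|Y'\|\le e$. By \eqref{eq:hoeff} and a union bound, with probability at least $1-n^{-4}$ all entries of $Y$ have modulus at most $\mu/\sqrt n$, where $\mu=C\sqrt{\log n}\geq 1$.

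Condition on such a $Y$ and consider the process
\[
X_{a,b}=b^*FDYa=\sum_i\xi_i\,(Ya)_i\,\overline{(F^*b)_i},\qquad a,b\in\Sigma_s .
\]
Since $\|Ya\|\le e$ and $\|F^*b\|\le1$ on $\Sigma_s$, inequality \eqref{eq:hoeff} gives
\begin{equation}\label{eq:incr}
\|X_{a,b}-X_{a',b'}\|_{\psi_2}\lesssim\|Y(a-a')\|_\infty+\|F^*(b-b')\|_\infty .
\end{equation}

Put $\Delta=\mu\sqrt{s/n}$. For every $s$-sparse $a$ we have $\|Ya\|_\infty\le\Delta\|a\|$. In particular, $\Sigma_s$ has diameter at most $2\Delta$ in the norm $\|Y\cdot\|_\infty$. For $0<\epsilon\le2\Delta$ we claim that
\begin{equation}\label{eq:cover}
\log\mathcal N(\Sigma_s,\|Y\cdot\|_\infty,\epsilon)\lesssim\min\Big\{s\log\big(n(1+2\Delta/\epsilon)\big),\ \frac{\Delta^2}{\epsilon^2}\log^2n\Big\}.
\end{equation}
The first bound is the volumetric estimate on each support. The second is Maurey's argument, as in \cite{RV08}. Each $a\in\Sigma_s$ is the mean of a random vector with values in the $4n$-point set $\sqrt{2s}\,\{\pm e_j,\pm\mathrm ie_j: j\in[n]\}$. By Hoeffding's inequality and a union bound over the coordinates, some average $\tilde a$ of $m$ of these points satisfies $\|Y(a-\tilde a)\|_\infty\lesssim\Delta\sqrt{\log n/m}$. There are at most $(4n)^m$ such averages. Taking $m=\lceil C(\Delta/\epsilon)^2\log n\rceil$ proves the claim.

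The bound \eqref{eq:cover} also holds with $F^*$ in place of $Y$. We use its first part for $\epsilon\le\Delta/\sqrt s$ and its second part for larger $\epsilon$. The entropy integral of $\Sigma_s\times\Sigma_s$ for the metric in \eqref{eq:incr} is then $O(\Delta\log^2n)$. As $X_{0,0}=0$, Theorem \ref{dudley} with $\tau=\log n$ shows that, with probability at least $1-n^{-4}$,
\[
\sup_{a,b}|X_{a,b}|\lesssim\Delta\log^2n\lesssim(\log n)^{-1/2}.
\]
A union bound over $t,t'$ finishes the proof.
\end{proof}

\begin{lem}\label{net}
Let $s$ be an integer with $s_0\le s\le n$, let $0<\epsilon\le\epsilon_0$, and put $\eta=\epsilon^{21/20}$. For some $\ell\le T$, let $G_0,\dots,G_{\ell-1}$ be fixed flat matrices, and let $E_0,\dots,E_{\ell-1}$ be diagonal matrices whose diagonal entries are all independent copies of $\xi$. For $v\in\C^n$ define $v^0=v$ and $v^{j+1}=G_jE_jv^j$.

With probability at least $1-n^{-4}$, there is no $v$ with $\|v\|\le3$ and $\nu(v,2\eta)\le2s$ for which $4800$ distinct indices $j$ satisfy
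\begin{equation}\label{eq:drop}
\nu(v^j,\epsilon/2)\ge s\qquad\text{and}\qquad\nu(v^{j+1},2\eta)\le3n/4 .
\end{equation}
\end{lem}

\begin{proof}
We repeatedly use that $n/s\le\log^6n$, while $1/\epsilon$ and $1/\eta$ exceed any fixed power of $\log n$.

Let $\mathcal M$ be an $\eta$-net of $3\Sigma_{\min(2s,n)}$ with
\[
|\mathcal M|\le(en/s)^{2s}(7/\eta)^{4s}\le\eta^{-5s}.
\]
A vector $v$ as in the statement lies within $3\eta$ of some $w\in\mathcal M$. Then $\|v^j-w^j\|\le3e\eta\le9\eta$ for all $j$, and so
\[
\nu(v^j-w^j,\epsilon/4)\le(36\eta/\epsilon)^2n\le s/2,\qquad\nu(v^j-w^j,27\eta)\le n/9 .
\]
Therefore \eqref{eq:drop} implies
\begin{equation}\label{eq:dropw}
\nu(w^j,\epsilon/4)\ge s/2\qquad\text{and}\qquad\nu(w^{j+1},29\eta)\le7n/8 .
\end{equation}

Fix $w\in\mathcal M$ and condition on $E_0,\dots,E_{j-1}$, which determine $w^j$. By Lemma \ref{smallball} and the identity $\eta/\epsilon=\eta^{1/21}$, the conditional probability of \eqref{eq:dropw} is at most
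\[
\big(C(n/s)^5\eta^{1/21}\big)^{s/32}\le\big(\eta^{1/25}\big)^{s/32}=\eta^{s/800}.
\]
So \eqref{eq:dropw} holds for a prescribed set of $4800$ indices with probability at most $\eta^{6s}$. A union bound over the sets of indices and over $\mathcal M$ gives the failure probability $2^T\eta^{s}\le n^{-4}$.
\end{proof}

The last ingredient concerns one step and one fixed vector. A union bound over the positions of the small entries would cost $e^{cn}$, which is too much when $s$ is much smaller than $n$. We avoid it by passing to a square minor of order about $s$.

\begin{lem}\label{smallball}
Let $F$ be flat, and let $D=\diag(\xi_1,\dots,\xi_n)$ with independent copies $\xi_i$ of $\xi$. Let $\epsilon,\eta>0$, and let $v$ be a fixed vector with $\nu(v,\epsilon)\ge s$ for an integer $s\ge1$. Then
\[
\P\big(\nu(FDv,\eta)\le7n/8\big)\le\Big(C\Big(\frac ns\Big)^5\frac\eta\epsilon\Big)^{\lceil s/16\rceil}.
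\]
\end{lem}

\begin{proof}
Put $r=\lceil s/16\rceil$ and $\beta=en/r$. Fix a set $I_0$ of $s$ indices with $|v_i|>\epsilon/\sqrt n$. There are at most $\beta^{2r}$ pairs $(J,I)$ with $J\subseteq[n]$, $I\subseteq I_0$, and $|J|=|I|=r$. Call such a pair \emph{heavy} if
\[
|\det F_{J,I}|^2\ge(16\beta^2)^{-r}.
\]

Let $Z\subseteq[n]$ satisfy $|Z|\ge n/8$. The matrix $F_{Z,I_0}$ has $s$ columns, norm at most $1$, and squared Frobenius norm at least $s/8$. Hence at least $r$ of its singular values are at least $1/4$. By the Cauchy--Binet formula, the squared moduli of its $r\times r$ minors sum to at least $16^{-r}$. So there is a heavy pair with $J\subseteq Z$. Taking for $Z$ the set where $|(FDv)_i|\le\eta/\sqrt n$, we see that the event in the lemma implies
\begin{equation}\label{eq:heavy}
\|(FDv)_J\|\le\eta
\end{equation}
for some heavy pair $(J,I)$.

Fix a heavy pair and condition on the $\xi_i$ with $i\notin I$. Then $(FDv)_J=B\xi_I+b$, where $B=F_{J,I}\diag(v_I)$ and $b$ is fixed. Let $g=(g_i)_{i\in I}$ be independent of $D$, with independent entries uniform on the discs about $0$ of radii $\rho_i=\eta/(\sqrt r\,|v_i|)$. Then $\|Bg\|\le\eta$, so \eqref{eq:heavy} implies $\|B(\xi_I+g)+b\|\le2\eta$. This confines $\xi_I+g$ to a subset of $\C^r$ of volume
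\[
\frac{\pi^r(2\eta)^{2r}}{r!\,|\det B|^2}\le\prod_{i\in I}\frac{4\pi\eta^2\cdot 16e\beta^2}{r|v_i|^2}.
\]
By \eqref{eq:conc}, the independent variables $\xi_i+g_i$ have planar densities at most $T/(\pi\rho_i)$. The probability of \eqref{eq:heavy} is therefore at most
\[
\prod_{i\in I}\frac{64eT\beta^2\eta}{\sqrt r\,|v_i|}\le\Big(64T\beta^3\frac\eta\epsilon\Big)^r .
\]
Sum over the heavy pairs and use $\beta\le16en/s$.
\end{proof}

This completes the proof of Theorem \ref{main}. The theorem concerns exact arithmetic, and we now deduce a statement about the computed factors. We use the standard floating point model with unit roundoff $\mach$, without overflow or underflow \cite{Higham}. The assumption on $E_0$ below is much weaker than the usual error bound for the fast Fourier transform.

\begin{cor}\label{float}
In the setting of Theorem \ref{main}, suppose that $\mach\|A\|\|A^{-1}\|\le c/(\sqrt nK^2)$, for a sufficiently small absolute constant $c$. With probability at least $1-\delta$, the following holds for every stored matrix $UA+E_0$ with $\|E_0\|\le n^2\mach\|A\|$. Floating point elimination without pivoting succeeds, and the computed factors satisfy
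\[
\|\hat L\hat R-UA\|\lesssim\sqrt n\,K\,\mach\|A\| .
\]
\end{cor}

\begin{proof}
We work on the event \eqref{eq:sumh}, on which $\sum_kh_k\le K$. Call a matrix $E$ \emph{small} if $\|E\|\|A^{-1}\|\le1/(2K)$. We have $UA+E=(W+EH^{-1})H$. For small $E$, the leading blocks of the first factor have inverses of norm at most $2h_k$. By Lemma \ref{reduction}, exact elimination on $UA+E$ then succeeds, and $\|S_k(UA+E)\|\le100h_k\|A\|$.

Suppose that after $k-1$ steps the computed quantities satisfy
\[
UA+E_{k-1}=\sum_{j<k}\hat l_j\hat r_j+\hat S_{k-1}
\]
with $E_{k-1}$ small. This holds for $k=1$. By uniqueness of the partial factorization, $\hat S_{k-1}=S_{k-1}(UA+E_{k-1})$. So the next pivot is nonzero, and the rank-one matrix $lr$ that an exact step would subtract has norm at most $100(h_{k-1}+h_k)\|A\|$.

In step $k$, each entry undergoes a bounded number of operations. Hence $\hat l_k\hat r_k+\hat S_k=\hat S_{k-1}+\Delta_k$, with $|\Delta_k|\lesssim\mach(|\hat S_{k-1}|+|lr|)$ entrywise. It follows that
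\[
\|\Delta_k\|\le\|\Delta_k\|_F\lesssim\sqrt n\,(h_{k-1}+h_k)\,\mach\|A\| .
\]
Thus $E_k=E_0+\sum_{j\le k}\Delta_j$ has norm $O(\sqrt nK\mach\|A\|)$, with a constant independent of $k$. It is again small, by the choice of $c$. The case $k=n$ is the claim.
\end{proof}

Finally, we show that the exponent in the bound on $\Gamma$ cannot be improved, even with dense unitary multipliers on both sides.

\begin{prop}\label{lower}
For any pair $(U,U')$ of random $n\times n$ unitary matrices there is a fixed unitary matrix $A$ such that $\P\big(\Gamma(UAU')\ge cn^2\big)\ge1/2$.
\end{prop}

\begin{proof}
By Fubini's theorem, it suffices to prove this when $A$ is Haar distributed and independent of $(U,U')$. Then $W=UAU'$ is Haar distributed as well.

For $1\le k<n$, the nonzero block of $S_k(W)$ is the inverse of the trailing block of $W^{-1}=W^*$. The two diagonal blocks of a unitary matrix have the same smallest singular value. Hence $\|S_k(W)\|=1/\smin(W_{[k]})$.

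The first $k$ columns of $W$ are distributed as $G(G^*G)^{-1/2}$, where $G$ is a standard complex Gaussian $n\times k$ matrix. In this representation, $\smin(W_{[k]})\le\smin(G_{[k]})/\smin(G)$. Let $n/4\le k\le n/2$. With probability at least $0.9$, we have both $\smin(G_{[k]})\lesssim n^{-1/2}$ \cite{Edelman} and $\smin(G)\gtrsim\sqrt n$ \cite{Vershynin}, and then $\|S_k(W)\|\gtrsim n$. By Markov's inequality, with probability at least $0.8$ this occurs for at least half of these values of $k$.
\end{proof}

\end{document}
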